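\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1}:}

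\begin{document}

\title[Failure of weak-strong uniqueness]{Failure of weak-strong uniqueness for the equations of rank-one convex adiabatic thermoelasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical solutions of adiabatic thermoelasticity are unique among entropy solutions when the internal energy is strongly quasiconvex. We show that hyperbolicity is not enough. For an open set of frame-indifferent, uniformly rank-one convex energies in three dimensions, a homogeneous body at rest can start to move. The motion is Lipschitz, conserves energy locally, and is of class $C^1$ except at a single point of space-time. In particular, the small oscillation hypothesis in Dafermos' uniqueness theorem of 1986 cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the uniqueness of classical solutions in adiabatic thermoelasticity. For a body of unit reference density which receives no heat, the equations in Lagrangian coordinates are
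\begin{equation}\label{e:thermo}
\begin{split}
\partial_tF-\nabla v&=0,\\
\partial_tv-\Div\Sigma&=0,\\
\partial_t\big(\tfrac12|v|^2+e\big)-\Div(\Sigma^Tv)&=0 .
\end{split}
\end{equation}
Here $y(t,x)\in\R^3$ is the position at time $t$ of the particle $x\in\R^3$, $F=\nabla y$ and $v=\partial_ty$. The material is specified by its internal energy $e(F,\eta)$, where $\eta>0$ is the entropy. The stress is $\Sigma=e_F$ and the temperature $e_\eta$ is positive. An entropy solution is a weak solution with $\partial_t\eta\ge0$. If $\eta$ is constant, \eqref{e:thermo} is the system of elastodynamics for the stored energy $W=e(\cdot,\eta)$, together with the local conservation of mechanical energy.

Since $F$ is a gradient, the system is hyperbolic as soon as $e$ is convex in the directions of the wave cone, that is
\begin{equation}\label{e:hyp}
D^2e(F,\eta)\big[(a\otimes n,\tau),(a\otimes n,\tau)\big]\ge c_0\big(|a|^2|n|^2+\tau^2\big)
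\end{equation}
for all $a,n\in\R^3$ and $\tau\in\R$. Weak-strong uniqueness is the statement that a classical solution is the only entropy solution with its initial data. For convex energies it goes back to Dafermos \cite{Daf79} and DiPerna \cite{DiP}, and for polyconvex energies we refer to \cite{DST,CGT}. Koumatos and Spirito \cite{KS} proved it for elastodynamics under strong quasiconvexity, see also \cite{KV}. Galanopoulou, Vikelis and Koumatos \cite{GVK} extended this result to \eqref{e:thermo}, and their work is our starting point. Under convexity on the wave cone alone, Dafermos \cite{Daf86} proved uniqueness among those bounded entropy solutions whose local oscillation is sufficiently small.

Thus the known results add to hyperbolicity either a condition on the material or a condition on the weak solution. To our knowledge, it has remained open whether both can be dropped for bounded solutions. By \v{S}ver\'ak's example \cite{Sv}, \eqref{e:hyp} does not imply quasiconvexity, so an affine deformation may have more energy than some of its compactly supported perturbations. This does not say that any such perturbation can be reached by a motion which balances momentum and energy everywhere.

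We show that weak-strong uniqueness does fail under \eqref{e:hyp}, and that it fails for a constant solution. In Theorem \ref{t:main} and Corollary \ref{c:main} we construct a smooth, frame-indifferent energy which satisfies \eqref{e:hyp} everywhere, and a Lipschitz motion $y$ solving \eqref{e:thermo} with constant entropy, such that
\[
y(t,x)=x\quad\text{for }|x|\ge ct,\qquad y(t,\cdot)\ne\mathrm{id}\quad\text{for }t>0 .
\]
Every $y(t,\cdot)$ is a $C^1$ diffeomorphism, and $(F,v)$ is continuous except at the origin of space-time. There are no shocks, so no admissibility criterion for shocks can exclude this solution. The one discontinuity is unavoidable, because continuous solutions are covered by \cite{Daf86}. The result persists under small perturbations of the energy, and there are also solutions which produce entropy.

The closest earlier example is due to Pericak-Spector and Spector \cite{PSS}. They obtain a second entropy solution from homogeneous data by opening a cavity, so their deformation is discontinuous and their strain is unbounded. Mao and Qu \cite{MQ1,MQ2} used convex integration to prove non-uniqueness of weak solutions in hyperbolic elastodynamics, and \cite{MQ1} contains $C^1$ motions starting from rest. No entropy condition is imposed there. For the Euler equations there are non-unique entropy solutions which are bounded \cite{DS10} or even continuous \cite{DK,GK}. In that case the entropy is convex, and such solutions cannot branch from a classical one. Finally, our stored energy is frame-indifferent and rank-one convex but not quasiconvex. A function with these three properties was already found by Conti, Dolzmann and Dondl \cite{CDD}.

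The proof has two parts. First, a four-wave version of \v{S}ver\'ak's construction gives a \emph{nucleus}: a compactly supported deformation which has negative energy and is almost in equilibrium. We let it expand slowly and self-similarly. Second, the forces left out of balance are cancelled by the mean stress of short acoustic waves, whose energy is supplied by the nucleus. The waves are added by an iteration modelled on those of Nash \cite{Nash} and of De Lellis and Sz\'ekelyhidi \cite{DS13}, with an unresolved energy flux as in \cite{DK,GK}. Frame-indifference imposes a nonlinear constraint on this iteration, namely the symmetry of $\Sigma F^T$, which has to be preserved exactly at every step.

The rest of the article is arranged as follows. Section 2 fixes notation and defines subsolutions, and Section 3 introduces the stored energy. In Section 4 we state the main theorem and deduce it from two results: the existence of the nucleus, proved in Section 5, and a convex integration theorem, proved in Section 6. Appendix A contains the proof of a lemma on the divergence operator.

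\section{Preliminaries}

\subsection{Stored energies:}
We write $\M$ for the $3\times3$ matrices with the Euclidean norm, $\Sy$ for the symmetric ones, and $B$ for the open unit ball of $\R^3$. The divergence of a matrix field is taken row by row. A smooth function $W:\M\to\R$ is \emph{frame-indifferent} if $W(RF)=W(F)$ for all $R\in SO(3)$, and then $DW(F)F^T\in\Sy$. Its \emph{acoustic tensor} in the direction $n$ is the symmetric matrix given by
\[
\mathbb A_W(F,n)a=\big(D^2W(F)[a\otimes n]\big)n .
\]
We work with the equations
\begin{equation}\label{e:main}
\begin{split}
\partial_t^2y&=\Div DW(\nabla y),\\
\partial_t\big(\tfrac12|\partial_ty|^2+W(\nabla y)+H\big)&=\Div\big(DW(\nabla y)^T\partial_ty\big),
\end{split}
\end{equation}
where the prescribed function $H(t,x)$ is the energy converted into heat. The case of constant entropy is $H=0$.

\subsection{Subsolutions:}
For $c,T>0$ let
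\[
\cC=\{(t,x):0<t\le T,\ |x|<ct\}.
\]
Compact subsets of $\cC$ may meet $\{t=T\}$. Let $W$ be frame-indifferent, and let $H$ be smooth on $(0,T]\times\R^3$ and zero outside $\cC$.

\begin{Definition}
A \emph{subsolution} is a pair $(y,Z)$ of smooth maps on $(0,T]\times\R^3$, where the \emph{defect} $Z=(\cE,S,Q)$ takes values in $\R\times\Sy\times\R^3$, with the following properties. Outside $\cC$ we have $y=x$ and $Z=0$. The fields $F=\nabla y$, $v=\partial_ty$ and
\begin{equation}\label{e:fluxes}
\Sigma=DW(F)+FS,\qquad E=\tfrac12|v|^2+W(F)+H+\cE,\qquad q=\Sigma^Tv+Q
\end{equation}
satisfy $|F-I|\le\frac12$ and
\begin{equation}\label{e:sub}
\partial_tv=\Div\Sigma,\qquad\partial_tE=\Div q .
\end{equation}
\end{Definition}

For fixed $v$ and invertible $F$, \eqref{e:fluxes} is a bijection between defects $Z$ and triples $(\Sigma,E,q)$ with $\Sigma F^T\in\Sy$. We shall also use the following consequence of the divergence theorem. If $Y$ and $\Sigma$ are smooth on $\R^3$, $\Sigma\nabla Y^T\in\Sy$, and outside a ball $Y$ is the identity and $\Sigma$ is constant, then
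\begin{equation}\label{e:equil}
\int\Div\Sigma=0,\qquad\int Y\times\Div\Sigma=0 .
\end{equation}
In particular, $\int v\,dx$ and $\int y\times v\,dx$ are constant in time for every subsolution.

\subsection{Inverting the divergence:}
Fix two smooth, nonnegative, radially nonincreasing functions $\psi_0,\psi_1$ of unit integral on $\R^3$, with $\{\psi_0>0\}=B$ and $\supp\psi_1\subset\frac12B$. For $0<d<1$ put $B^d=\{|\xi|\le1-d\}$. The next lemma is proved in Appendix A.

\begin{Lemma}\label{l:div}
Let $g:\R^3\to\R$ and $f:\R^3\to\R^3$ be smooth and supported in $B^d$. Let $Y$ be smooth and equal to the identity outside $B$, with $|\nabla Y-I|\le\frac12$. Suppose that
\[
\int g=0,\qquad\int f=0,\qquad\int Y\times f=0 .
\]
There are a smooth vector field $\mathcal Bg$ and a smooth $\Sy$-valued field $\mathcal R_Yf$, supported in $B^{d/3}$ and linear in $g$ and $f$ respectively, such that
\[
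\Div\mathcal Bg=g,\qquad\Div(\nabla Y\,\mathcal R_Yf)=f .
\]
They depend smoothly on a parameter if $g,f,Y$ do. If $g_j,f_j,Y_j$ are as above with the same $d$, and $g_j,f_j$ are uniformly bounded and tend to zero in distributions, then $\mathcal Bg_j\to0$ and $\mathcal R_{Y_j}f_j\to0$ uniformly.
\end{Lemma}

\section{The stored energy}

Consider the vertices of a regular tetrahedron,
\[
b_1=(1,1,1),\quad b_2=(1,-1,-1),\quad b_3=(-1,1,-1),\quad b_4=(-1,-1,1).
\]
The matrices $N_j=b_j\otimes b_j$ form a basis of
\[
L=\{G\in\Sy:G_{11}=G_{22}=G_{33}\},
\]
and every rank-one matrix in $L$ is a multiple of some $N_j$. Let $\cT$ be the group of the twelve rotations which permute the $b_j$. It is generated by $\diag(1,-1,-1)$ and the cyclic permutation of the axes. It fixes no nonzero vector, and only multiples of $I$ commute with it. A map $u$ is called \emph{equivariant} if $u(Rz)=Ru(z)$ for all $R\in\cT$.

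For $\det F>0$ let $G=G(F)=\sqrt{F^TF}-I$, and put
\[
\ell_1=G_{22}-G_{33},\qquad\ell_2=G_{33}-G_{11},\qquad\ell_3=G_{11}-G_{22}.
\]
Near $SO(3)$, our energy will be a small perturbation of the frame-indifferent function
\begin{equation}\label{e:P}
P(F)=\tr G+\Phi(G),\qquad\Phi(G)=\sum_{i=1}^3\ell_i^2\,\big(1+G_{ii}+K|G|^2\big).
\end{equation}

\begin{Lemma}\label{l:P}
There are $K,r_0,c_1>0$ such that, for $F\in\Sy$ with $|F-I|\le r_0$,
\begin{equation}\label{e:Pconv}
D^2P(F)[M,M]\ge c_1\dist^2(M,L)\qquad\text{for all }M\in\M .
\end{equation}
If also $F-I\in L$, then $P(F)=\tr(F-I)$ and $DP(F)=I$.
\end{Lemma}

\begin{proof}
The derivative of $\tr G$ is the rotation $R$ in the polar decomposition $F=R(I+G)$. As $\Phi$ and $D\Phi$ vanish on $L$, the last assertion follows.

Let $K\ge1$ and $r_0\le1/(4K)$. The constants $C$ below do not depend on $K$. Differentiating the polar decomposition at the symmetric matrix $F$ in the direction $M$ gives $M=\Omega F+\dot G$, with $\Omega$ skew and $\dot G\in\Sy$. Hence
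\[
D^2(\tr G)[M,M]=\Omega:M=\Omega:\Omega F\ge\tfrac12|\Omega|^2 .
\]
The bracket in \eqref{e:P} is at least $\frac34$, and its derivative in the direction $\dot G$ is bounded by $2|\dot G|$. With $\dot\ell=\ell(\dot G)$ we obtain
\[
D^2\Phi[\dot G,\dot G]\ge\tfrac32|\dot\ell|^2-8|\ell||\dot\ell||\dot G|+2K|\ell|^2|\dot G|^2
\ge\tfrac12|\dot\ell|^2+(2K-16)|\ell|^2|\dot G|^2 .
\]
Since $G$ is affine on positive symmetric matrices, $D^2G[\dot G,\dot G]=0$. Moreover $|D\Phi|\le C|\ell|$. So, for small $r_0$, the remaining term of the chain rule satisfies
\[
\big|D\Phi:D^2G[M,M]\big|\le C|\ell||\Omega|\big(|\Omega|+|\dot G|\big)\le\tfrac14|\Omega|^2+C|\ell|^2|\dot G|^2 .
\]
For large $K$ we conclude that $D^2P[M,M]\ge\frac14|\Omega|^2+\frac12|\dot\ell|^2$, which implies \eqref{e:Pconv}.
\end{proof}

We next select the acoustic waves used in Section 6. For unit vectors $n_k,a_k$ and a speed $s_k>0$ set
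\begin{equation}\label{e:modes}
\Gamma_k=\tfrac12D^3P(I)[a_k\otimes n_k,a_k\otimes n_k],\qquad
q_k=-s_k\big(D^2P(I)[a_k\otimes n_k]\big)^Ta_k ,
\end{equation}
and $\zeta_k=(s_k^2,\Gamma_k,q_k)$. The entries of $\zeta_k$ are the mean energy, stress and energy flux of a small wave, per unit mean square amplitude.

\begin{Lemma}\label{l:modes}
There are triples $(n_k,a_k,s_k)$, $k=1,\dots,18$, such that the following hold.
\begin{itemize}
\item[(a)] $s_k^2$ is a simple eigenvalue of $\mathbb A_P(I,n_k)$ with eigenvector $a_k$. Moreover $\Gamma_k\in\Sy$ and $a_k\cdot\Gamma_kn_k=0$.
\item[(b)] There are linear forms $\Lambda_k$ on $\R\times\Sy\times\R^3$ and $\kappa\in(0,1]$ such that $Z=\sum_k\Lambda_k(Z)\zeta_k$ for all $Z=(\cE,S,Q)$, and $\Lambda_k(Z)>0$ whenever $\cE>0$ and $|(S,Q)|\le4\kappa\cE$.
\end{itemize}
\end{Lemma}

\begin{proof}
For a unit vector $n$,
\[
a\cdot\mathbb A_P(I,n)a=\tfrac12\big(|a|^2-(a\cdot n)^2\big)+2|\ell(a\otimes n)|^2 .
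\]
Also, $\Gamma$ is the coefficient of $\alpha^2$ in $DP(I+\alpha\,a\otimes n)$.

\emph{Three longitudinal waves.} Take $a=n=e_1$. The acoustic tensor is $\diag(4,\frac12,\frac12)$, so $s=2$, and $q=-8e_1$. On positive diagonal matrices $DP=I+D\Phi$. Hence $\Gamma$ is the gradient of $\sum_i\ell_i^2G_{ii}$ at $e_1\otimes e_1$, that is
\[
\Gamma=I-e_1\otimes e_1 .
\]
The other two waves are obtained by permuting the axes.

\emph{Six shear waves.} Take $a=e_1$ and $n=(e_2\pm e_3)/\sqrt2$. The acoustic tensor has the eigenvalues $\frac12,1,\frac72$, with eigenvectors $a,n,a\times n$, so $s^2=\frac12$. For $F=I+\alpha\,a\otimes n$ we have, up to $O(\alpha^3)$,
\begin{align*}
R&=I+\tfrac\alpha2(a\otimes n-n\otimes a)-\tfrac{\alpha^2}8(a\otimes a+n\otimes n),\\
G&=\tfrac\alpha2(a\otimes n+n\otimes a)+\tfrac{\alpha^2}8(3n\otimes n-a\otimes a).
\end{align*}
The diagonal of $G$ is $\alpha^2(-\frac18,\frac3{16},\frac3{16})+O(\alpha^3)$. Thus $\Phi$ contributes to $DP$ the term $\alpha^2\diag(-\frac54,\frac58,\frac58)+O(\alpha^3)$, and
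\[
\Gamma=-\tfrac18(a\otimes a+n\otimes n)+\tfrac58(I-3a\otimes a).
\]
The other four waves are again obtained by permuting the axes.

To each of these nine triples we add $(-n,-a,s)$, which has the same $\Gamma$ and the opposite $q$. Part (a) is now clear. The three longitudinal matrices $\Gamma$ span the diagonal matrices and sum to $2I$. The six shear matrices sum to $-\frac12I$, and the differences between the two signs span the off-diagonal part of $\Sy$. The longitudinal vectors $q$ span $\R^3$. It follows that $\mathbf e=(1,0,0)$ is a combination of all the $\zeta_k$ with strictly positive coefficients, and that the $\zeta_k$ span $\R\times\Sy\times\R^3$. Choose a linear right inverse $(\Lambda_k)$ of $(\lambda_k)\mapsto\sum\lambda_k\zeta_k$ which sends $\mathbf e$ to these coefficients. Then (b) holds by continuity and homogeneity.
\end{proof}

The perturbation is built from the polynomial
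\begin{equation}\label{e:g}
g(r)=\sum_{j=1}^4r_j^2-56\,r_1r_2r_3r_4+8\sum_{i<j<k}r_i^2r_j^2r_k^2,\qquad r\in\R^4 ,
\end{equation}
which satisfies $\partial_j^2g\ge2$ for each $j$. To extend the energy to all of $\M$ we use
\[
\Pi(F)=\tfrac18\big(1+\tfrac13|F|^2\big)^3-\det F .
\]
This function is uniformly rank-one convex. Since $\det F\le(|F|^2/3)^{3/2}$, it is nonnegative and vanishes exactly on $SO(3)$. Fix $\pi_0>0$ such that $\det F>0$ and $|G|<r_0$ on $\{\Pi\le3\pi_0\}$. Then fix $r_1\in(0,r_0]$ with
\[
\cU:=\{|F-I|\le r_1\}\subset\{\Pi<\pi_0\}.
\]
Let $\Theta_1$ be smooth, equal to $1$ on $(-\infty,2\pi_0]$ and to $0$ on $[3\pi_0,\infty)$. Let $\Theta_2$ be smooth and convex, with $\Theta_2=0$ on $(-\infty,\pi_0]$ and $\Theta_2'=1$ on $[2\pi_0,\infty)$.

Given $\rho\in(0,r_1]$, put $\eps=\rho/100$. Write the orthogonal projection of $G(F)$ onto $L$ as $\eps\sum_jr_j(F)N_j$, and define
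\begin{equation}\label{e:W}
\Psi(F)=g(r(F)),\qquad W_\delta=\Theta_1(\Pi)\,(P+\delta\Psi)+K_1\Theta_2(\Pi).
\end{equation}
The function $W_\delta$ is smooth on $\M$ and frame-indifferent, and it equals $P+\delta\Psi$ on $\cU$. We have $W_\delta(I)=0$ and $DW_\delta(I)=I$. Both $P$ and $\Psi$ are invariant under $F\mapsto RFR^T$ for $R\in\cT$.

\begin{Lemma}\label{l:W}
For every sufficiently small $\delta>0$ one can choose $K_1$ so that $W=W_\delta$ satisfies, for some $c_0,C>0$,
\begin{enumerate}
\item[$(H_1)$] $D^2W(F)[a\otimes n,a\otimes n]\ge c_0|a|^2|n|^2$ for all $F\in\M$ and $a,n\in\R^3$;
\item[$(H_2)$] $c_0|F|^6-C\le W(F)\le C(1+|F|^6)$ and $|DW(F)|\le C(1+|F|^5)$;
\item[$(H_3)$] $D^2W(I)$ is positive definite on $\M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We claim that for small $\delta$ the Hessian of $P+\delta\Psi$ is positive on rank-one matrices at each point of the compact set $\{\Pi\le2\pi_0\}$. By frame-indifference it is enough to consider positive symmetric $F$. If the claim fails, there are $\delta_i\to0$, $F_i\to F$ and unit rank-one matrices $M_i\to M$ with
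\[
D^2P(F_i)[M_i,M_i]+\delta_iD^2\Psi(F_i)[M_i,M_i]\le0 .
\]
By \eqref{e:Pconv}, $M\in L$ and $D^2\Psi(F)[M,M]\le0$. But then $M$ is a multiple of some $N_j$, and this contradicts $\partial_j^2g\ge2$.

The function $\Theta_2(\Pi)$ is rank-one convex, and uniformly so on $\{\Pi\ge2\pi_0\}$. The first term of $W_\delta$ has compact support. Hence $(H_1)$ holds for large $K_1$, and $(H_2)$ is clear. Finally, $D^2\Psi(I)$ is nonnegative on $\M$ and positive definite on $L$, which together with \eqref{e:Pconv} gives $(H_3)$.
\end{proof}

\section{Failure of weak-strong uniqueness}

We can now state the main result. Its proof uses Theorems \ref{t:nucleus} and \ref{t:ci}, which are stated and proved in the next two sections.

\begin{Theorem}\label{t:main}
Let $0<\rho<1$. There are a smooth frame-indifferent function $W_*:\M\to\R$ satisfying $(H_1)$--$(H_3)$ and numbers $\eps_*,h_*>0$ with the following property. Let $W$ be smooth and frame-indifferent with $\|W-W_*\|_{C^4(\cU)}\le\eps_*$, and let $T>0$, $0<c\le\eps_*$ and $0\le h\le h_*$. Put $H(t,x)=h\,\psi_0(x/ct)$ for $t>0$ and $H=0$ for $t\le0$. Then there is a Lipschitz map $y:(-\infty,T]\times\R^3\to\R^3$ such that
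\begin{enumerate}
\item[(1)] $y$ satisfies \eqref{e:main} in the sense of distributions on $(-\infty,T)\times\R^3$;
\item[(2)] $y(t,x)=x$ whenever $|x|\ge ct$, and in particular for $t\le0$;
\item[(3)] $y(t,\cdot)$ differs from the identity for every $t\in(0,T]$;
\item[(4)] away from $(t,x)=(0,0)$, $y$ is of class $C^1$ and $|\partial_ty|+|\nabla y-I|\le\rho$.
\end{enumerate}
In particular, every $y(t,\cdot)$ is an orientation-preserving $C^1$ diffeomorphism of $\R^3$.
\end{Theorem}

\begin{proof}
We may assume that $\rho\le\rho_*$, where $\rho_*$ and $m=m(\rho)$ are the constants of Theorem \ref{t:ci}. For small $\delta$, Theorem \ref{t:nucleus} gives an equivariant map $Y$ with $|\nabla Y-I|\le\rho/4$, fields $S_*$, $\cE_*$ and a number $\mu>0$. The functions $Y-\xi$, $S_*$, $\cE_*$ are smooth with compact support in $B$, and
\[
\Div\big(DW_\delta(\nabla Y)+\nabla YS_*\big)=0,\quad|S_*|\le\kappa\cE_*,\quad\int_B\big(W_\delta(\nabla Y)+\cE_*\big)=-\mu .
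\]
Moreover $\cE_*+\mu\le C_*\delta$. Fix $\delta$ so small that Lemma \ref{l:W} applies and
\[
\|W_\delta-P\|_{C^4(\cU)}\le\rho/2,\qquad\cE_*+2\mu\psi_0\le m .
\]
Set $W_*=W_\delta$ and $h_*=\mu/2$. Note that $Y$ is not the identity, because $\mu>0$. Below, $o(1)$ refers to $\eps_*\to0$.

\step{1} We look for a subsolution of the form
\[
y_0(t,x)=ct\,Y(\xi),\qquad Z_0=(\cE,S,Q)(\xi),\qquad\xi=\frac{x}{ct}.
\]
Then $F=\nabla Y$ and $v=cV$, where $V=Y-(\nabla Y)\xi$ has compact support in $B$. With $\bar E=E-W(I)$, equations \eqref{e:sub} become
\begin{equation}\label{e:ss}
-c^2(\nabla V)\xi=\Div_\xi\Sigma,\qquad-c\,\xi\cdot\nabla\bar E=\Div_\xi q .
\end{equation}
Consider
\[
f=-c^2(\nabla V)\xi-\Div\big(DW(\nabla Y)+\nabla YS_*\big).
\]
This field is supported in a fixed compact subset of $B$ and is uniformly $o(1)$. It satisfies $\int f=\int Y\times f=0$. Indeed, the second term of $f$ is covered by \eqref{e:equil}, and for the first term both integrals are vectors fixed by $\cT$. By Lemma \ref{l:div}, $S=S_*+\mathcal R_Yf$ solves the first equation in \eqref{e:ss}, and $|S-S_*|\le o(1)\psi_0$.

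\step{2} Put $\cE=\cE_*+\mu'\psi_0$, where $\mu'$ is chosen so that
\[
\bar E=\tfrac{c^2}2|V|^2+W(\nabla Y)-W(I)+\cE_*+(\mu'+h)\psi_0
\]
has zero integral. Then $\mu'=\mu-h+o(1)\in[\mu/4,2\mu]$, so $0<\cE\le m$ in $B$. The smooth field
\[
p_0(\xi)=\frac{\xi}{|\xi|^3}\int_0^{|\xi|}(\psi_0-\psi_1)(r)\,r^2dr
\]
has divergence $\psi_0-\psi_1$. For $|\xi|\ge\frac12$ the integral equals $-\int_{|\xi|}^\infty\psi_0r^2dr$. Since $\psi_0$ is nonincreasing, this shows that $|p_0|\le C\psi_0$ everywhere. Now
\[
p=(\mu'+h)p_0+\mathcal B\big(\bar E-(\mu'+h)(\psi_0-\psi_1)\big)
\]
satisfies $\Div p=\bar E$. Hence $q=c(3p-\bar E\xi)$ solves the second equation in \eqref{e:ss}. The corresponding defect $Q=q-c\,\Sigma^TV$ obeys $|Q|\le Cc\,\psi_0$. Therefore, if $\eps_*$ is small,
\[
|(S,Q)|\le\kappa\cE_*+o(1)\psi_0\le\kappa\cE,\qquad|v|+|F-I|\le\rho/2,\qquad\|W-P\|_{C^4(\cU)}\le\rho .
\]

\step{3} Apply Theorem \ref{t:ci} to $(y_0,Z_0)$ with $\sigma_0<c\max|Y-\xi|$. We obtain a $C^1$ solution $y$ on $(0,T]\times\R^3$ with $y=x$ outside $\cC$ and $|y-y_0|\le\sigma_0t$. This gives (3). Extend $y$ by $y=x$ for $t\le0$. Then (2) and (4) hold, $y$ is Lipschitz, and \eqref{e:main} holds away from the origin. The densities and fluxes in \eqref{e:main} are bounded. Cutting off a test function in a ball of radius $r$ about the origin of $\R^4$ therefore produces an error $O(r^3)$, and (1) follows.
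\end{proof}

\begin{Corollary}\label{c:main}
The internal energy $e(F,\eta)=W_*(F)+\eta^2$ is smooth and frame-indifferent, satisfies \eqref{e:hyp} everywhere, and has positive temperature for $\eta>0$. For every $T>0$, system \eqref{e:thermo} has infinitely many bounded entropy solutions on $[0,T]$ with the constant data $(F,v,\eta)=(I,0,1)$, both on $\R^3$ and on the unit torus. Each of them is continuous except at one point of space-time. They can be chosen either with constant entropy or with nonzero entropy production.
\end{Corollary}

\begin{proof}
Take $y$ from Theorem \ref{t:main} and $\eta=\sqrt{1+H}$. Then \eqref{e:main} is \eqref{e:thermo}, and $\partial_t\eta\ge0$ because $\psi_0$ is radially nonincreasing. The entropy is constant exactly when $h=0$. Translations in $x$ give infinitely many solutions. If $cT<\frac12$, the functions $y-x$ and $\eta$ can be extended periodically.
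\end{proof}

\begin{Remark}
On the scope of the result:
\begin{enumerate}
\item By $(H_2)$, the energy in Corollary \ref{c:main} has the regularity and growth assumed in \cite{GVK}, with exponents $6$ and $2$. So quasiconvexity cannot be replaced by \eqref{e:hyp} in \cite{GVK}, nor by $(H_1)$ in \cite{KS}, and the small oscillation hypothesis cannot be dropped from \cite{Daf86}. For $h=0$ the same motion solves \eqref{e:thermo} for every $e$ with $e(\cdot,1)=W$, whatever the thermal coupling.
\item Every homogeneous state $\bar F$ close to $I$ is also non-unique. To see this, apply Theorem \ref{t:main} to $F\mapsto W_*(F\bar F)$ and consider $y(t,\bar Fx)$.
\item The rest state is under the hydrostatic tension $DW_*(I)=I$. Subtracting the null Lagrangian $\det F$ from $W_*$ makes it stress-free. This does not affect \eqref{e:main}, $(H_1)$ or $(H_2)$, but $(H_3)$ is lost.
\item Our energy is anisotropic. We do not know whether the solutions are limits of vanishing viscosity, or whether they can be smooth for $t>0$.
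\end{enumerate}
\end{Remark}

\section{A nucleus of negative energy}

By Lemma \ref{l:modes}, a stress defect $S$ can be produced by waves of energy $|S|/\kappa$. In this section we find a deformation whose energy remains negative after this cost is added.

\begin{Theorem}\label{t:nucleus}
Let $0<\rho\le r_1$. There is a constant $C_*$ such that for every sufficiently small $\delta>0$ there are an equivariant map $Y$ with $Y-\xi\in C_c^\infty(B;\R^3)$ and $|\nabla Y-I|\le\rho/4$, fields $S_*\in C_c^\infty(B;\Sy)$ and $\cE_*\in C_c^\infty(B)$, and a number $\mu>0$, satisfying
\begin{gather*}
\Div\big(DW_\delta(\nabla Y)+\nabla YS_*\big)=0,\qquad|S_*|\le\kappa\cE_*,\\
\int_B\big(W_\delta(\nabla Y)+\cE_*\big)\,d\xi=-\mu,\qquad\cE_*+\mu\le C_*\delta .
\end{gather*}
\end{Theorem}

\begin{proof}
We begin on the torus $\mathbb T=\R^3/2\pi\mathbb Z^3$, with normalised measure and mean value $\la\cdot\ra$.

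\step{1} Consider the equivariant map
\[
u_0(z)=\eps\sum_jb_j\sin z_j,\qquad z_j:=b_j\cdot z .
\]
Its gradient lies in $L$ and has norm at most $12\eps<\rho/8$. At $\bar F=I+\nabla u_0$ we have $r_j=\cos z_j$. Any three of the phases $z_j$ are independent and uniformly distributed modulo $2\pi$, and the four sum to zero. Hence the conditional mean of $r_2r_3r_4$ given $z_1$ is $\frac14\cos z_1$, and that of $r_2^2r_3^2$ is $\frac14$. By \eqref{e:g} and symmetry,
\begin{equation}\label{e:crit}
\la g(r)\ra=2-7+4=-1,\qquad\la\partial_jg(r)\,|\,z_j\ra=(2-14+12)\cos z_j=0 .
\end{equation}

\step{2} We show that for every $\sigma>0$ there is a smooth, periodic, equivariant $u_1$ such that
\begin{equation}\label{e:corr}
\Xi:=D^2P(\bar F)[\nabla u_1]+D\Psi(\bar F)=\Xi_0+\Xi_1,
\end{equation}
where $\Div\Xi_0=0$, $\la\Xi_0\ra=0$ and $\|\Xi_1\|_{L^2}\le\sigma$.

Equip the mean-zero maps in $H^1(\mathbb T;\R^3)$ with the product $(u,w)=\la\nabla u:\nabla w\ra$. Define a bounded self-adjoint operator $\mathcal L$ and a vector $\varphi$ by
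\[
(\mathcal Lu,w)=\la D^2P(\bar F)[\nabla u,\nabla w]\ra,\qquad(\varphi,w)=\la D\Psi(\bar F):\nabla w\ra .
\]
If $\mathcal Lw=0$, then $\nabla w\in L$ almost everywhere by \eqref{e:Pconv}. The real and imaginary parts of the Fourier coefficient of $\nabla w$ at frequency $k$ have the form $a\otimes k$ and lie in $L$. It follows that $\nabla w=\sum_jh_j(z_j)N_j$ for some periodic $h_j\in L^2$. By \eqref{e:crit},
\[
(\varphi,w)=\eps^{-1}\sum_j\la\partial_jg(r)\,h_j(z_j)\ra=0 .
\]
So $\varphi$ is orthogonal to the kernel of $\mathcal L$, and lies in the closure of its range. Choose a smooth $u_1$ with $\|\mathcal Lu_1+\varphi\|\le\sigma$. Averaging over $\cT$ preserves this bound, so we may take $u_1$ equivariant.

The gradient part $\Xi_1$ in the Helmholtz decomposition of $\Xi$ has norm $\|\mathcal Lu_1+\varphi\|$, and it remains to show that $\la\Xi\ra=0$. This matrix commutes with $\cT$, so it suffices to compute its trace. We have $I=\frac14\sum_jN_j\in L$. Since $DP$ is constant along $L$ by Lemma \ref{l:P}, $D^2P(\bar F)[I]=0$. Also $\la D\Psi(\bar F):I\ra=0$ by \eqref{e:crit}. This proves \eqref{e:corr}.

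\step{3} From now on the symbol $O(\cdot)$ may depend on $u_1$, but not on $\delta$. Put $u=u_0+\delta u_1$ and $F_\tau=I+\tau\nabla u$ for $\tau\in[0,1]$. For small $\delta$ we have $|F_\tau-I|\le\rho/6$. By Lemma \ref{l:P} and Taylor's formula,
\begin{equation}\label{e:cell}
\begin{gathered}
\la W_\delta(F_\tau)\ra=\delta\la g(\tau r)\ra+O(\delta^2),\\
\|DW_\delta(F_\tau)-I\|_{C^2}=O(\delta),\qquad DW_\delta(F_1)=I+\delta\Xi+O(\delta^2).
\end{gathered}
\end{equation}
We claim that there are periodic symmetric fields $S_\tau$, smooth in $(\tau,z)$ and with $S_0=0$, such that $\Sigma_\tau=DW_\delta(F_\tau)+F_\tau S_\tau$ is divergence-free with mean $I$, and
\begin{equation}\label{e:cellS}
\|S_\tau\|_{L^\infty}=O(\delta),\qquad\|S_1\|_{L^2}\le C\sigma\delta+O(\delta^2),
\end{equation}
where $C$ is an absolute constant.

For a periodic matrix field $M$ let
\[
M^\sharp=\big((\det F_\tau)^{-1}MF_\tau^T\big)\circ(\mathrm{id}+\tau u)^{-1}
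\]
be its Piola transform. It is divergence-free if and only if $M$ is, and in that case $\la M^\sharp\ra=\la MF_\tau^T\ra=\la M\ra$. For a unit vector $n$ and any vector $d$ put
\begin{equation}\label{e:symn}
\mathsf S_n(d)=d\otimes n+n\otimes d-(d\cdot n)\,n\otimes n ,
\end{equation}
which is symmetric and satisfies $\mathsf S_n(d)n=d$. Let $\mathbb Q$ be the Fourier multiplier which keeps the mean of a matrix field and, for $k\ne0$, replaces its coefficient $\hat M(k)$ by $\mathsf S_n(\hat M(k)n)$ with $n=k/|k|$. It is bounded on every $H^j$ and annihilates divergence-free fields of zero mean. Moreover $M-\mathbb QM$ is always divergence-free with zero mean.

The field $DW_\delta(F_\tau)^\sharp$ is symmetric by frame-indifference. Therefore
\[
(F_\tau S_\tau)^\sharp=-\mathbb Q\big(DW_\delta(F_\tau)^\sharp-I\big)
\]
defines a symmetric $S_\tau$ for which $\Sigma_\tau$ is divergence-free with mean $I$. On the right-hand side we may replace $I$ by $M^\sharp$, for any divergence-free $M$ with mean $I$. The choice $M=I$ and the embedding $H^2\subset L^\infty$ give the first bound in \eqref{e:cellS}. The choice $M=I+\delta\Xi_0$ gives the second.

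\step{4} Fix $\sigma$ with $C\sigma\le\kappa/4$, and with it $u_1$. By \eqref{e:crit}, \eqref{e:cell} and \eqref{e:cellS}, the quantity
\[
J(\tau)=\la W_\delta(F_\tau)+\kappa^{-1}|S_\tau|\ra
\]
is $O(\delta)$ uniformly in $\tau$, and $J(1)\le-\delta/2$ for small $\delta$. We can thus fix a radial cut-off $\chi\in C_c^\infty(B;[0,1])$, independent of $\delta$ and equal to $1$ on most of $B$, such that $\int_BJ(\chi(\xi))\,d\xi<0$ for all small $\delta$.

Now keep $\delta$ fixed, let $\lambda\to\infty$, and set
\[
Y(\xi)=\xi+\lambda^{-1}\chi(\xi)u(\lambda\xi),\qquad S^\lambda(\xi)=S_{\chi(\xi)}(\lambda\xi).
\]
The map $Y$ is equivariant, and $|\nabla Y-I|\le\rho/4$ for large $\lambda$. The stress $DW_\delta(\nabla Y)+\nabla YS^\lambda$ differs from $\Sigma_{\chi(\xi)}(\lambda\xi)$ by a term of size $O(\lambda^{-1})$ with bounded gradient. Its divergence $f$ is bounded because $\Div_z\Sigma_\tau=0$, and tends to zero in distributions because $\la\Sigma_\tau\ra=I$. It is supported in $\supp\chi$ and satisfies $\int f=\int Y\times f=0$ by \eqref{e:equil}. By Lemma \ref{l:div}, $S_*=S^\lambda-\mathcal R_Yf$ solves the required equation, and $S_*-S^\lambda\to0$ uniformly. Averaging the periodic integrand gives
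\[
\int_B\big(W_\delta(\nabla Y)+\kappa^{-1}|S_*|\big)\,d\xi\longrightarrow\int_BJ(\chi)\,d\xi<0 .
\]
For large $\lambda$ the left-hand side is negative, and $\sup|S_*|$ and $\int_BW_\delta(\nabla Y)$ are $O(\delta)$. It remains to take for $\cE_*$ a smooth, compactly supported majorant of $\kappa^{-1}|S_*|$ which is uniformly close to it.
\end{proof}

\section{Convex integration}

Throughout this section $W$ is smooth and frame-indifferent, and
\begin{equation}\label{e:close}
\|W-P\|_{C^4(\cU)}\le\rho .
\end{equation}
Constants denoted by $C,C_0,C_1$ depend only on $P$. In particular, they do not depend on $\rho$, $c$, $T$ or $H$. We write $Dy=(\partial_ty,\nabla y)$. The basic step subtracts a multiple of one of the vectors $\zeta_k$ of Lemma \ref{l:modes} from the defect.

\begin{Proposition}\label{p:step}
There are $\rho_1\in(0,r_1]$ and $C_0$ such that the following holds for $\rho\le\rho_1$. Let $(y,Z)$ be a subsolution with $|v|+|F-I|\le\rho$ and $|Z|\le1$. Let $1\le k\le18$, and let $\gamma$ be smooth with compact support in $\cC$ and $0\le\gamma\le\rho$. Then there is a compact set $\mathcal K\subset\cC$ containing $\supp\gamma$ such that, for every $\sigma>0$, some subsolution $(y',Z')$ coincides with $(y,Z)$ outside $\mathcal K$ and satisfies
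\begin{gather}
|y'-y|\le\sigma,\qquad|Dy'-Dy|\le C_0\gamma+\sigma,\label{e:step1}\\
|Z'-Z+\gamma^2\zeta_k|\le C_0\gamma\,(\rho\gamma+|Z|)+\sigma .\label{e:step2}
\end{gather}
\end{Proposition}

\begin{proof}
Write $X=(t,x)$, $n=n_k$ and $\mathbb A(X)=\mathbb A_W(F(X),n)$. If $\rho_1$ is small, then by \eqref{e:close} and Lemma \ref{l:modes}\,(a) there are a smooth speed $s(X)$ and a smooth unit vector $a(X)$ with
\[
\mathbb Aa=s^2a,\qquad|s-s_k|+|a-a_k|\le C\rho .
\]
Since $a_k\cdot\Gamma_kn=0$, there is a constant vector $b$ with $(s_k^2-\mathbb A_P(I,n))b=\Gamma_kn$. Thus
\begin{equation}\label{e:second}
|\mathbb Ab+\Gamma_kn-s^2b|\le C\rho .
\end{equation}

\step{1} \emph{The waves.} We freeze the speed on a mesh of size $\tau$. Take a partition of unity $\sum_{i\in\mathbb Z^4}\chi_i^2=1$ with $\chi_i(X)=\chi(X/\tau-i)$ and $\chi\in C_c^\infty((-1,1)^4)$. Each point lies in $\supp\chi_i$ for at most one $i$ from each of the sixteen classes modulo $2$. Fix sixteen rationally independent positive numbers, one for each class, and let $\xi_i$ be the number attached to the class of $i$. Keep the finitely many $i$ for which $\supp\chi_i$ meets $\supp\gamma$, choose $X_i$ in the intersection, and define the phases
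\[
\phi_i(X)=\xi_i\big(n\cdot x-s(X_i)t\big).
\]

A \emph{profile} is a smooth function $p(X,\vartheta)$, $2\pi$-periodic in each $\vartheta_i$, which depends on $\vartheta_i$ only where $X\in\supp\chi_i\cap\supp\gamma$. We write $\la p\ra$ for its mean in $\vartheta$, and $p^\lambda(X)=p(X,\lambda\phi(X))$. By rational independence, each nonconstant Fourier mode of a profile gives a nonzero frequency in $x$. Hence
\begin{equation}\label{e:avg}
p^\lambda(t,\cdot)-\la p\ra(t,\cdot)\to0\quad\text{in distributions, uniformly in }t,
\end{equation}
as $\lambda\to\infty$. Define the profiles
\[
\alpha=\sqrt2\,\gamma\sum_i\chi_i\cos\vartheta_i,\qquad\beta=\alpha^2-\gamma^2,\qquad A=\alpha a+\beta b .
\]
They have zero mean, and $|\alpha|\le C\gamma$, $|\beta|\le C\gamma^2$.

Let $\mathcal P$ be the class of profiles of the form $p=\alpha p_1(X)+\beta p_2(X)$. Such a profile is a finite sum $\sum_\nu p_\nu(X)\cos(\nu\cdot\vartheta)$, where $\nu\cdot\vartheta$ is $\vartheta_i$, $2\vartheta_i$, or $\vartheta_i\pm\vartheta_{i'}$ with $i,i'$ in different classes. We identify $\nu$ with $-\nu$. In each case
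\[
\nu\cdot\phi=\xi_\nu(n\cdot x-c_\nu t)
\]
with constants $\xi_\nu\ne0$ and $c_\nu$, and $|c_\nu-s(X)|\le C'\tau$ on $\supp p_\nu$. Here and below $C'$ may depend on $y,Z,\gamma$, but not on $\tau$. Let $\mathsf s$ be the operator which multiplies the mode $\nu$ by $c_\nu$. For each fixed pair $p_1,p_2$,
\[
|\mathsf sp-sp|+|\mathsf s^2p-s^2p|\le C'\tau .
\]
The main perturbation of $y$ is
\[
w=\sum_\nu\frac{A_\nu(X)}{\lambda\xi_\nu}\sin(\lambda\,\nu\cdot\phi).
\]
To leading order, the velocity and the gradient of $y+w$ are given by the profiles
\[
\hat v=v-\mathsf sA,\qquad\hat F=F+A\otimes n .
\]
For small $\rho_1$ we have $|\hat F-I|\le r_1/2$.

\step{2} \emph{Expansion of the fluxes.} We denote by $\err$ any profile which vanishes outside $\supp\gamma$ and is bounded by $C\gamma(\rho\gamma+|Z|)+C'\tau$. Note that $\gamma^3\le\rho\gamma^2$. Let $(\Sigma^*,E^*,q^*)$ be obtained from $\hat v$, $\hat F$ and the desired defect $Z^*=Z-\gamma^2\zeta_k$ by \eqref{e:fluxes}. We expand by Taylor's formula. In the terms which are quadratic in $\gamma$ we replace $(W,F,a,s)$ by $(P,I,a_k,s_k)$, at the cost of an error $\err$. By \eqref{e:modes}, the terms quadratic in $A$ contribute $\alpha^2\zeta_k$, and $Z^*$ contributes $-\gamma^2\zeta_k$. Thus
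\begin{equation}\label{e:taylor}
\begin{aligned}
\Sigma^*&=\Sigma+\tilde\Sigma+\err,&\qquad\tilde\Sigma&:=D^2W(F)[A\otimes n]+\beta\Gamma_k,\\
E^*&=E+\tilde E+\err,&\tilde E&:=(\Sigma n-sv)\cdot A+\beta s_k^2,\\
q^*&=q+\tilde q+\err,&\tilde q&:=\tilde\Sigma^Tv-s\Sigma^TA+\beta q_k .
\end{aligned}
\end{equation}
The profiles $\tilde\Sigma,\tilde E,\tilde q$ belong to $\mathcal P$. From $\mathbb Aa=s^2a$, \eqref{e:second} and $q_k\cdot n=-s_k^3$ we get
\begin{equation}\label{e:almost}
\begin{split}
\tilde\Sigma n-s^2A&=\beta(\mathbb Ab+\Gamma_kn-s^2b)=\err,\\
\tilde q\cdot n+s\tilde E&=(\tilde\Sigma n-s^2A)\cdot v+\beta s_k^2(s-s_k)=\err .
\end{split}
\end{equation}

\step{3} \emph{Exact profiles.} We now find profiles $(\hat\Sigma,\hat E,\hat q)=(\Sigma^*,E^*,q^*)+\err$ with $\hat\Sigma\hat F^T\in\Sy$ and
\begin{gather}
\la\hat\Sigma\ra=\Sigma,\qquad\la\hat E\ra=E,\qquad\la\hat q\ra=q,\label{e:means}\\
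(\hat\Sigma-\Sigma)n=-\mathsf s(\hat v-v),\qquad(\hat q-q)\cdot n=-\mathsf s(\hat E-E).\label{e:fast}
\end{gather}
By \eqref{e:taylor} and \eqref{e:almost}, we may take
\[
\hat E=E+\tilde E,\qquad\hat q=q+\tilde q-(\tilde q\cdot n+\mathsf s\tilde E)\,n .
\]
For the stress, we first correct the normal component. With $\mathsf S_n$ as in \eqref{e:symn}, put
\[
\Sigma^\circ=\Sigma^*+\hat F\,\mathsf S_n\big(\hat F^{-1}(\Sigma n+\mathsf s^2A-\Sigma^*n)\big).
\]
Then $\Sigma^\circ=\Sigma^*+\err$, $\Sigma^\circ n=\Sigma n+\mathsf s^2A$ and $\Sigma^\circ\hat F^T\in\Sy$. Taking the mean of the last matrix gives
\[
\la\Sigma^\circ\hat F^T\ra=\la\Sigma^\circ\ra F^T+\tfrac12\sum_\nu c_\nu^2A_\nu\otimes A_\nu ,
\]
so that $\la\Sigma^\circ\ra F^T\in\Sy$. Consequently $S^\circ=F^{-1}(\Sigma-\la\Sigma^\circ\ra)$ is symmetric. It satisfies $S^\circ=\err$ and $S^\circ n=0$, and hence $\hat FS^\circ=FS^\circ$. The profile $\hat\Sigma=\Sigma^\circ+FS^\circ$ has all the required properties.

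Let $\hat Z$ be the defect which corresponds to $(\hat v,\hat F,\hat\Sigma,\hat E,\hat q)$ under \eqref{e:fluxes}. Then $\hat Z=Z^*+\err$. We fix $\tau$ so small that the terms $C'\tau$ in this estimate and in $|\hat v-v|\le C\gamma+C'\tau$ are less than $\sigma/2$. From now on only $\lambda$ varies.

\step{4} \emph{Linear and angular momentum.} Choose $t_0>0$ and $d\in(0,\frac12)$ with
\[
\supp\gamma\subset\{t>t_0,\ |x|\le(1-d)ct\},
\]
and let $\mathcal K=\{t_0\le t\le T,\ |x|\le(1-d/3)ct\}$. Put $\psi(x)=(ct_0)^{-3}\psi_1(x/ct_0)$ and
\[
\tilde y=y+w-\psi\int w\,dx,\qquad y'=\tilde y+\psi\,\omega(t)\times x .
\]
For any $\omega$ we have $\int\partial_ty'=\int\partial_ty$. We choose $\omega$ so that $\mathcal J[y']=\mathcal J[y]$ as well, where $\mathcal J[y]=\int y\times\partial_ty\,dx$.

The integral of $w$ against a smooth function decays faster than any power of $\lambda$, together with its time derivatives. The same holds for the terms of $\int w\times\partial_tw\,dx$ which oscillate in $x$. Since $A_\nu\times A_\nu=0$, the remaining terms are $(2\lambda^2\xi_\nu^2)^{-1}\int A_\nu\times\partial_tA_\nu\,dx$. Hence $\mathcal J[\tilde y]-\mathcal J[y]=O(\lambda^{-2})$ in $C^1([t_0,T])$, and this difference vanishes near $t_0$. The condition on $\omega$ is the differential equation
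\[
\big(\mathbb I_\lambda(t)+\mathbb K(\omega)\big)\dot\omega+\mathbb J_\lambda(t)\omega=\mathcal J[y]-\mathcal J[\tilde y],\qquad\omega(t_0)=0 .
\]
Here $\mathbb K$ is linear in $\omega$ and independent of $\lambda$, and
\[
\mathbb I_\lambda z=\int\psi\,\tilde y\times(z\times x)\,dx,\qquad\mathbb J_\lambda z=\int\psi\,(z\times x)\times\partial_t\tilde y\,dx .
\]
These matrices converge in $C^1([t_0,T])$ to the matrices $\mathbb I,\mathbb J$ computed from $y$. As $\psi$ is radial and $|y(t,x)-y(t,0)-x|\le\rho|x|$,
\[
z\cdot\mathbb Iz=\int\psi\,(z\times y)\cdot(z\times x)\,dx\ge\big(\tfrac23-\rho\big)|z|^2\int\psi|x|^2dx .
\]
So for large $\lambda$, by Gr\"onwall's inequality, the equation has a smooth solution on $[t_0,T]$ with $\|\omega\|_{C^2}=O(\lambda^{-2})$. It vanishes near $t_0$ and we extend it by zero. Then
\begin{equation}\label{e:exp}
Dy'=(\hat v,\hat F)^\lambda+\lambda^{-1}p^\lambda+r_\lambda,\qquad\|r_\lambda\|_{C^1}=O(\lambda^{-2}),
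\end{equation}
for a profile $p$. In particular, \eqref{e:step1} and $|\nabla y'-I|\le\frac12$ hold for large $\lambda$.

\step{5} \emph{Removal of the residuals.} Let $v',F',\Sigma',E',q'$ be the fields associated with $(y',\hat Z^\lambda)$ by \eqref{e:fluxes}, and put
\[
f=\partial_tv'-\Div\Sigma',\qquad g=\partial_tE'-\Div q' .
\]
These residuals are supported in $\{t>t_0,\ |x|\le(1-d)ct\}$. By \eqref{e:exp},
\[
(v',\Sigma',E',q')=(\hat v,\hat\Sigma,\hat E,\hat q)^\lambda+\lambda^{-1}\tilde p^\lambda+\tilde r_\lambda,\qquad\|\tilde r_\lambda\|_{C^1}=O(\lambda^{-1}),
\]
for a profile $\tilde p$. The spatial gradients of all phases are parallel to $n$, so the terms of order $\lambda$ in $f$ and $g$ cancel by \eqref{e:fast}. The terms of order one are the $X$-derivatives $\partial_t\hat v-\Div\hat\Sigma$ and $\partial_t\hat E-\Div\hat q$, plus $\vartheta$-derivatives of $\tilde p$. They have zero mean, by \eqref{e:means} and \eqref{e:sub}. By \eqref{e:avg}, $f(t,\cdot)$ and $g(t,\cdot)$ are bounded and tend to zero in distributions, uniformly in $t$. Moreover, by \eqref{e:equil} and Step 4,
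\[
\int f\,dx=\frac d{dt}\int\partial_ty\,dx=0,\qquad\int y'\times f\,dx=\frac d{dt}\mathcal J[y]=0 .
\]
Let $\bar g(t)=\int g\,dx$. Apply Lemma \ref{l:div} at each time, after rescaling $\{|x|<ct\}$ to $B$. We obtain smooth fields $S^c\in\Sy$ and $q^c\in\R^3$, supported in $\mathcal K$ and tending to zero uniformly, with
\[
\Div(F'S^c)=f,\qquad\Div q^c=g-\psi\bar g .
\]
Define
\[
Z'=\hat Z^\lambda+\Big(-\psi\int_0^t\bar g,\ \ S^c,\ \ q^c-(F'S^c)^Tv'\Big).
\]
Then $(y',Z')$ satisfies \eqref{e:sub}, and \eqref{e:step2} holds for large $\lambda$.
\end{proof}

We now iterate Proposition \ref{p:step}.

\begin{Theorem}\label{t:ci}
There is $\rho_*\in(0,r_1]$ such that for every $\rho\in(0,\rho_*]$ there is $m>0$, independent of $W,c,T,H$, with the following property. Let $W$ satisfy \eqref{e:close}, and let $(y_0,Z_0)$ be a subsolution with
\[
|\partial_ty_0|+|\nabla y_0-I|\le\rho/2,\qquad0<\cE_0\le m,\qquad|(S_0,Q_0)|\le\kappa\cE_0\qquad\text{in }\cC .
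\]
Then for every $\sigma_0>0$ there is a weak solution $y\in C^1((0,T]\times\R^3;\R^3)$ of \eqref{e:main} with $y=x$ outside $\cC$, $|y-y_0|\le\sigma_0t$ and $|\partial_ty|+|\nabla y-I|\le\rho$.
\end{Theorem}

\begin{proof}
For $j\ge0$ and $t\in(0,T]$ put
\[
m_j(t)=\Big(\frac34\Big)^j\frac Tt\,m,\qquad
d_j(t)=\sqrt{m_j(t)}\;\mathbf 1_{\{m_j(t)\le4m\}}+2^{-j}\sqrt m .
\]
The weight $T/t$ keeps each stage away from the origin. We have $\sum_jd_j(t)\le17\sqrt m$ for every $t$, and the series converges uniformly on compact subsets of $(0,T]$. Let $C_1$ be the constant in \eqref{e:stage} below, and set $\Delta_j=C_1\sum_{i<j}d_i$. We take $\rho_*=\min\{\rho_1,\kappa/(8C_1)\}$, and $m$ so small that
\begin{equation}\label{e:m}
17C_1\sqrt m\le\min\{\kappa/12,\ \rho/2\}.
\end{equation}
We construct subsolutions $(y_j,Z_j)$ which satisfy, in $\cC$,
\begin{equation}\label{e:ind}
\begin{gathered}
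0<\cE_j\le\min\{m_j,\ m\exp\Delta_j\},\qquad|(S_j,Q_j)|\le\kappa_j\cE_j,\\
|\partial_ty_j|+|\nabla y_j-I|\le\rho/2+\Delta_j ,
\end{gathered}
\end{equation}
where $\kappa_j=\kappa+12\Delta_j\le2\kappa$. These bounds hold for $j=0$. Assume them for some $j$, so that in particular $\cE_j\le2m$.

\step{1} Let $\chi\in[0,1]$ be a smooth function of $\cE_j/m_j$ which equals $1$ where $\cE_j\ge\frac23m_j$ and $0$ where $\cE_j\le\frac12m_j$. On its support $m_j\le4m$. Hence this support is a compact subset of $\cC$, and $\chi\sqrt{\cE_j}\le d_j$. By Lemma \ref{l:modes}\,(b), with $\mathbf e=(1,0,0)$, the functions
\[
\gamma_k=\chi\sqrt{\Lambda_k\big(Z_j-\tfrac12\cE_j\mathbf e\big)}
\]
are smooth, and
\[
\sum_k\gamma_k^2\zeta_k=\chi^2\big(Z_j-\tfrac12\cE_j\mathbf e\big),\qquad\gamma_k\le C\chi\sqrt{\cE_j}\le Cd_j .
\]
Apply Proposition \ref{p:step} successively with $\gamma_1,\dots,\gamma_{18}$. Each time, choose $\sigma$ below the minimum over $\mathcal K$ of both $2^{-j}\sqrt m\,\cE_j$ and $2^{-j}\sigma_0t/36$. By \eqref{e:step1} and \eqref{e:step2}, all intermediate defects are bounded by $C\cE_j$, and all intermediate derivatives differ from $Dy_j$ by at most $Cd_j$. If $C_1$ exceeds these constants, \eqref{e:m} shows that the hypotheses of the proposition hold at every step. The resulting subsolution $(y_{j+1},Z_{j+1})$ satisfies $|y_{j+1}-y_j|\le2^{-j-1}\sigma_0t$ and, for a suitable $C_1$ depending only on $P$,
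\begin{equation}\label{e:stage}
\begin{gathered}
|\partial_t(y_{j+1}-y_j)|+|\nabla(y_{j+1}-y_j)|\le C_1d_j,\\
\big|Z_{j+1}-(1-\chi^2)Z_j-\tfrac12\chi^2\cE_j\mathbf e\big|\le C_1(\rho\chi^2+d_j)\,\cE_j .
\end{gathered}
\end{equation}

\step{2} We verify \eqref{e:ind} for $j+1$. The last bound is immediate. Since $C_1\rho\le\kappa/8\le\frac18$,
\[
\big(1-\tfrac58\chi^2-C_1d_j\big)\cE_j\le\cE_{j+1}\le\big(1-\tfrac38\chi^2+C_1d_j\big)\cE_j .
\]
As $C_1d_j\le\frac18$, this gives $\frac14\cE_j\le\cE_{j+1}\le m\exp\Delta_{j+1}$. Where $\chi=1$ we have $\cE_{j+1}\le\frac34\cE_j\le m_{j+1}$. Elsewhere $\cE_{j+1}\le\frac98\cdot\frac23m_j=m_{j+1}$. Finally, using $\kappa\le\kappa_j\le2$,
\begin{align*}
|(S_{j+1},Q_{j+1})|&\le\kappa_j\big(1-\tfrac78\chi^2\big)\cE_j+C_1d_j\cE_j\\
&\le\kappa_j\cE_{j+1}+3C_1d_j\cE_j\le(\kappa_j+12C_1d_j)\,\cE_{j+1}.
\end{align*}
This completes the induction.

By \eqref{e:stage}, for every $t_0>0$ the maps $y_j-x$ converge in $C^1([t_0,T]\times\R^3)$. On the same set $Z_j\to0$ uniformly, by \eqref{e:ind}. Passing to the limit in \eqref{e:sub} gives \eqref{e:main}, and the stated bounds follow by summation.
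\end{proof}

\section*{Appendix A. Proof of Lemma \ref{l:div}}

\begin{proof}
We take for $\mathcal B$ the Bogovski\u{\i} operator
\[
\mathcal Bg(\xi)=\int g(z)\,(\xi-z)\int_1^\infty\psi_1\big(z+r(\xi-z)\big)\,r^2\,dr\,dz .
\]
It has the following standard properties, see for instance \cite{CM}. If $g\in C_c^\infty(B)$ has zero integral, then $\Div\mathcal Bg=g$. The support of $\mathcal Bg$ lies in the convex hull of $\supp g\cup\supp\psi_1$. For every $j\ge0$, $\|\mathcal Bg\|_{W^{j+1,4}}\le C_j\|g\|_{W^{j,4}}$.

Next suppose that $Y$ is the identity. Symmetric solutions with compact support were constructed in \cite{IO}. Here we obtain them from $\mathcal B$ by the classical Belinfante symmetrisation. Let $M=\mathcal Bf$, taken row by row. The matrix $\int M_{ij}=-\int\xi_jf_i$ is symmetric, so we may define $\Upsilon_{ijk}=\frac12\big(\mathcal B(M_{ij}-M_{ji})\big)_k$ and
\[
(\mathcal Rf)_{ij}=M_{ij}-\sum_k\partial_k\big(\Upsilon_{ijk}+\Upsilon_{kij}+\Upsilon_{kji}\big).
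\]
The bracket is antisymmetric in $j,k$, so $\Div\mathcal Rf=f$. Its first term removes the skew part of $M$, and the sum of the other two is symmetric in $i,j$. Hence $\mathcal Rf\in\Sy$. The operator $\mathcal R$ has the same support property and the same bounds as $\mathcal B$.

In general, $Y$ is a diffeomorphism which maps $B$ onto itself, and $Y$ and $Y^{-1}$ have Lipschitz constants at most $\frac32$ and $2$. With $F=\nabla Y$, the field $\tilde f=(f/\det F)\circ Y^{-1}$ is supported in $B^{d/2}$ and satisfies $\int\tilde f=\int\xi\times\tilde f=0$. Put
\[
\mathcal R_Yf=(\det F)\,F^{-1}\big((\mathcal R\tilde f)\circ Y\big)F^{-T}.
\]
This field is symmetric and supported in $B^{d/3}$, and $\Div(F\mathcal R_Yf)=f$ by the Piola identity. Smooth dependence on parameters follows from the formulae and the bounds.

For the last assertion, note that $\int\tilde f_j\cdot\varphi=\int f_j\cdot(\varphi\circ Y_j)\to0$ for every test function $\varphi$, because the functions $\varphi\circ Y_j$ are uniformly bounded and equi-Lipschitz. So $\tilde f_j$ and $g_j$ tend to zero weakly in $L^4$. The embedding $W^{1,4}(B)\subset C(\overline B)$ is compact, and the conclusion follows.
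\end{proof}

\begin{thebibliography}{99}

\bibitem{CGT} C. Christoforou, M. Galanopoulou and A. E. Tzavaras, \emph{Measure-valued solutions for the equations of polyconvex adiabatic thermoelasticity}, Discrete Contin. Dyn. Syst. 39 (2019), 6175--6206.

\bibitem{CDD} S. Conti, G. Dolzmann and P. Dondl, \emph{A frame-indifferent rank-one convex function in three dimensions which is not quasiconvex}, arXiv:2610.31886.

\bibitem{CM} M. Costabel and A. McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010), 297--320.

\bibitem{Daf79} C. M. Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. 70 (1979), 167--179.

\bibitem{Daf86} C. M. Dafermos, \emph{Quasilinear hyperbolic systems with involutions}, Arch. Ration. Mech. Anal. 94 (1986), 373--389.

\bibitem{DK} C. De Lellis and H. Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022), 2003--2059.

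\bibitem{DS10} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{DS13} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. 193 (2013), 377--407.

\bibitem{DST} S. Demoulini, D. M. A. Stuart and A. E. Tzavaras, \emph{Weak-strong uniqueness of dissipative measure-valued solutions for polyconvex elastodynamics}, Arch. Ration. Mech. Anal. 205 (2012), 927--961.

\bibitem{DiP} R. J. DiPerna, \emph{Uniqueness of solutions to hyperbolic conservation laws}, Indiana Univ. Math. J. 28 (1979), 137--188.

\bibitem{GVK} M. Galanopoulou, A. Vikelis and K. Koumatos, \emph{Weak-strong uniqueness for measure-valued solutions to the equations of quasiconvex adiabatic thermoelasticity}, arXiv preprint, September 2021.

\bibitem{GK} V. Giri and H. Kwon, \emph{On non-uniqueness of continuous entropy solutions to the isentropic compressible Euler equations}, Arch. Ration. Mech. Anal. 245 (2022), 1213--1283.

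\bibitem{IO} P. Isett and S.-J. Oh, \emph{On nonperiodic Euler flows with H\"older regularity}, Arch. Ration. Mech. Anal. 221 (2016), 725--804.

\bibitem{KS} K. Koumatos and S. Spirito, \emph{Quasiconvex elastodynamics: weak-strong uniqueness for measure-valued solutions}, Comm. Pure Appl. Math. 72 (2019), 1288--1320.

\bibitem{KV} K. Koumatos and A. Vikelis, \emph{$\mathcal A$-quasiconvexity, G\aa rding inequalities, and applications in PDE constrained problems in dynamics and statics}, SIAM J. Math. Anal. 53 (2021), 4178--4211.

\bibitem{MQ1} S. Mao and P. Qu, \emph{The null condition in elastodynamics leads to non-uniqueness}, arXiv:2502.07521.

\bibitem{MQ2} S. Mao and P. Qu, \emph{Non-uniqueness for the nonlinear dynamical Lam\'e system}, arXiv:2502.07385.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{PSS} K. A. Pericak-Spector and S. J. Spector, \emph{Nonuniqueness for a hyperbolic system: cavitation in nonlinear elastodynamics}, Arch. Ration. Mech. Anal. 101 (1988), 293--317.

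\bibitem{Sv} V. \v{S}ver\'ak, \emph{Rank-one convexity does not imply quasiconvexity}, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

\end{thebibliography}

\end{document}
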